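# Effective Plancherel–Sato–Tate equidistribution of Whittaker-weighted cusp forms on split groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bruggeman and Miatello proved that the Casimir and Hecke eigenvalues of cusp forms on Hilbert modular groups, weighted by Fourier coefficients, are jointly equidistributed. We prove their theorem with an error term and in every unit box of the spectrum. For spherical forms we extend it from $\mathrm{SL}_2$ over totally real fields to every split semisimple group over every number field. In particular we prove Zhou's orthogonality relation for Maass forms on $\mathrm{SL}_n(\mathbb Z)$ for all $n$, unconditionally, with a sharp cutoff and a power saving.

## 1. Introduction

### 1.1. Known results

Let $F$ be totally real, and let $\varpi$ run over the cuspidal representations for $\Gamma_0(I)\subset \mathrm{SL}_2(\mathcal O_F)$ with a fixed character and fixed parities $\xi_j$. Fix a finite set $P$ of primes not dividing $I$. Fix $r\neq0$ in the inverse different $\mathcal O'_F$, with $r\notin\mathfrak p\mathcal O_F'$ for $\mathfrak p\in P$. In the notation of [BM], put
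$$N(\Omega,J)=\sum_{\lambda_\varpi\in\Omega,\ \lambda_{\varpi,\mathfrak p}\in J_{\mathfrak p}\ (\mathfrak p\in P)}|c^r(\varpi)|^2,$$
$$N_0(\Omega,J)=\frac{2\sqrt{|D_F|}\,\mathrm{Vol}(\Gamma_0(I)\backslash \mathrm{SL}_2(F_\infty))}{(2\pi)^{[F:\mathbb Q]}}\ \mathrm{Pl}^{\rm BM}(\Omega)\prod_{\mathfrak p\in P}\mathrm{ST}_{\mathfrak p}(J_{\mathfrak p}).$$
Here the $J_{\mathfrak p}$ are intervals, and $\mathrm{Pl}^{\rm BM}$ and $\mathrm{ST}_{\mathfrak p}$ are the Plancherel and Sato–Tate measures of [BM]. Theorem 1.1 of [BM] gives
$$N(\Omega_t,J)=N_0(\Omega_t,J)+o(t^{|Q|}),\qquad \Omega_t=[-t,t]^Q\times\prod_{j\notin Q}[A_j,B_j],$$
for a nonempty set $Q$ of real places, under a condition on the endpoints $A_j,B_j$.

Miatello and Villanueva [MV] extended this to the operators $T_{\mathfrak p}$ on $\mathrm{GL}_2$, again without a rate. Logarithmic rates are known for unweighted $\mathrm{GL}_2$ families [MS, LW, LLW].

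For $\mathrm{SL}_n(\mathbb Z)$ the weight is $1/L(1,\phi,\mathrm{Ad})$. Zhou [Zh] conjectured an orthogonality relation for these weights and showed that it implies the weighted Sato–Tate law. The following is known.

* Versions of the conjecture hold for $n=3$ [Bl, GK, BBR] and $n=4$ [GSW4, Wo].
* Goldfeld, Stade and Woodbury [GSW] treat all $n$ with a particular smooth weight. They assume temperedness at infinity. For $n>5$ they also assume the Ishii–Stade conjecture and lower bounds for Rankin–Selberg $L$-functions. Thorner [Th] has recently obtained ineffective lower bounds for these $L$-functions.
* Jana [Ja] proves a variant for all $n$ in the analytic conductor aspect. It either includes the Eisenstein spectrum or imposes a supercuspidal local component. Comtat [Co] treats $\mathrm{GSp}_4$ in the level aspect.
* The unweighted problem has a different limit measure. It is solved in great generality in [MT, FM].

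### 1.2. What is new

The main results are Theorems 1 and 2 in §2, which hold for all split semisimple groups, all number fields and all fixed levels. Here are two special cases.

**Theorem A (Hilbert modular groups).** *The following hold uniformly in the intervals $J_{\mathfrak p}$.*

*(i) For arbitrary fixed $A_j,B_j$ and $t\ge2$,*
$$N(\Omega_t,J)=N_0(\Omega_t,J)+O(t^{|Q|}/\log t).$$

*(ii) Let $\Omega=\prod_j\Omega_j$. Suppose each $\Omega_j$ is either one discrete series eigenvalue $\frac{k_j}2(1-\frac{k_j}2)$ with $k_j\ge2$, or a subinterval of $[\frac14+(k_j-1)^2,\frac14+k_j^2]$ with $k_j\ge1$. Put $V=\prod_j k_j$. Then, uniformly in $\Omega$,*
$$N(\Omega,J)=N_0(\Omega,J)+O(V/\log 2V).$$

A full box in (ii) has Plancherel measure $\asymp V$. So equidistribution holds in each unit box, and in each single holomorphic weight, as soon as one coordinate is large.

**Theorem B (Zhou's orthogonality relation).** *Let $n\ge2$ and $D=n(n+1)/2-1$. Let $\phi$ run over the Hecke–Maass cusp forms for $\mathrm{SL}_n(\mathbb Z)$, with Laplace eigenvalues $\lambda_\phi$ and $A_\phi(1,\dots,1)=1$. There are $c_n,\delta,C>0$, depending only on $n$, such that for $\mathbf m,\mathbf m'\in\mathbb Z_{>0}^{n-1}$ and $T\ge2$,*
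$$\sum_{\lambda_\phi\le T^2}\frac{A_\phi(\mathbf m)\overline{A_\phi(\mathbf m')}}{L(1,\phi,\mathrm{Ad})}=c_n\mathbf 1_{\mathbf m=\mathbf m'}T^D+O_n\Big(T^{D-\delta}\prod_i(m_im_i')^C\Big).$$

Zhou singles out this cutoff and the cutoff $e^{-\lambda_\phi/T^2}$. The second case follows by partial summation. Our $\delta$ is small: where the earlier results for smooth weights apply, their savings are larger.

### 1.3. Method

We use Poincaré series supported so high in the cusp that no Kloosterman terms occur. Related support arguments appear in [LV, Appendix A] and [Ja].

Lindenstrauss and Venkatesh [LV] used the fact that the parameters of an Eisenstein series at different places are related. We amplify this relation over many primes. This removes the continuous spectrum with a power saving and needs no bounds for Rankin–Selberg $L$-functions.

Non-tempered forms are controlled by power sums, in the spirit of Turán's method.

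## 2. Setting and main theorems

### 2.1. Automorphic data

Let $F$ be a number field and $G$ a split semisimple Chevalley group of positive rank. Fix a Borel subgroup $\mathbf TN$, with Weyl group $W$, positive roots $\Sigma^+$, simple roots $\Delta$ and half sum $\rho$. Let $Z$ be the centre of $G(F)$.

Give $\mathfrak a=X_*(\mathbf T)\otimes\mathbb R$ a $W$-invariant inner product, and write $\nu_\alpha=\nu(\alpha^\vee)$. Define $H_v:G(F_v)\to\mathfrak a$ by $e^{\alpha(H_v(ntk))}=|\alpha(t)|_v$, using the standard maximal compact subgroups. Put $H=\sum_vH_v$.

Fix the following data:

* an open subgroup $K_f=\prod K_p\subset\prod G(\mathcal O_p)$ containing $Z$;
* a character $\chi$ of $K_f$;
* a nondegenerate character $\psi$ of $N(F)\backslash N(\mathbb A)$ that agrees with $\chi$ on $N(\mathbb A_f)\cap K_f$.

A prime $p$ is *good* if $K_p=G(\mathcal O_p)$, $\chi_p=1$, and $\psi_p$ has conductor $\mathcal O_p$ on each simple root group. Fix a finite set $P$ of good primes. Implied constants may depend on all these data. The letter $\delta$ denotes small positive constants.

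At each $v\mid\infty$ choose a character $\tau_v$ of the maximal compact subgroup $K_v$, of one of three types.

* *Spherical:* $\tau_v$ is trivial on $K_v^\circ$.
* *Odd:* $G=\mathrm{SL}_2$, $v$ is real, $\psi_v(n(x))=e^{2\pi ir_vx}$, and $\tau_v$ has weight $\operatorname{sgn}r_v$.
* *Discrete:* as in the odd case, but with weight $q_v\operatorname{sgn}r_v$, where $q_v\ge2$.

We assume that $\tau\chi$ is trivial on $Z$. No constant will depend on $\tau$. Let $\mathcal C$ be the set of spherical and odd places.

Let $\mathcal H\subset L^2(G(F)\backslash G(\mathbb A))$ be the subspace of right type $\tau\chi$. Let $\mathcal H_0$ consist of its cuspidal elements with Casimir eigenvalue $\frac{q_v}2(1-\frac{q_v}2)$ at each discrete place. Throughout, $f$ runs over an orthonormal basis of $\mathcal H_0$ of eigenvectors for the Hecke algebras at $\mathcal C$ and at the good primes.

Put $\Lambda_v=\mathfrak a$ and $l_v=1$ for $v\in\mathcal C$. Put $\Lambda_p=X_*(\mathbf T)$ and $l_p=\log \mathrm Np$ for good $p$. The Langlands or Satake parameter at $v$ is a quasi-character $x\mapsto e^{\nu(x)}$ of $\Lambda_v$, defined up to $W$. We write $\nu=\eta+i\theta$, where $\eta\in\mathfrak a^*$ and $\theta$ lies in the Pontryagin dual $\Theta_v$ of $\Lambda_v$. The measures $dx$ and $d\theta$ are dual Haar measures.

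A parameter is tempered if $\eta=0$. Parameters of unitary representations satisfy
$$\|\eta\|\le l_v\|\rho\|,\qquad w\theta=\theta\ \text{ and }\ w\eta=-\eta\ \text{ for some }w\in W. \tag{1}$$
We call a parameter *admissible* if it satisfies (1).

Let $s_\lambda(\nu)$ be the irreducible character of the dual group with highest weight $\lambda$. The Sato–Tate measure $\mathrm{ST}$ on $\Theta_p$ is the $W$-invariant probability measure given by Weyl's integration formula. The $s_\lambda$ are orthonormal for it.

### 2.2. Archimedean Whittaker functions

At a real spherical place, define
$$\mathcal M_\nu(x)=\sum_{m\in\mathbb Z_{\ge0}\Delta}b_m(\nu)e^{(\nu+2m)(x)},\qquad b_0=1,\quad (m,m+\nu)\,b_m=\sum_{\alpha\in\Delta}(\alpha,\alpha)\,b_{m-\alpha},\tag{2}$$
$$\Psi_\nu=\sum_{w\in W}\mathbf c(w\nu)\mathcal M_{w\nu},\qquad \mathbf c(\nu)=\prod_{\alpha>0}\Gamma(-\tfrac{\nu_\alpha}2),\qquad\gamma(\theta)=\prod_{\alpha>0}|\Gamma(\tfrac{1+i\theta_\alpha}2)|^2.\tag{3}$$
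At a complex place use instead $\Psi_{2\nu}(x/2)$, $\mathbf c(2\nu)$ and $\gamma(\theta)=\prod_{\alpha>0}|\Gamma(1+i\theta_\alpha)|^2$.

For $\mathrm{SL}_2(\mathbb R)$ put $Y=4e^{\alpha(x)}$, $dx=dY/Y$ and $s=\nu_\alpha/2$. In weight $q$ use
$$\Psi_\nu=2\sqrt{\pi/Y}\;W_{q/2,s}(Y),$$
where $W_{q/2,s}$ is the classical Whittaker function.

* For $q=0$ this agrees with (3).
* For $q=1$ put $\gamma=|\Gamma(1+i\theta_\alpha/2)|^2$. The expansion in (3) holds with $\mathbf c(\nu)=\Gamma(\frac12-s)$ and $\mathcal M_\nu=e^{\nu(x)}\sum_k b_kY^k$, where $b_0=1$ and $k(k+2s)b_k=-\frac12b_{k-1}+\frac14b_{k-2}$.
* For $q\ge2$ only $s=(q-1)/2$ occurs. Then $\Psi=2\sqrt\pi\,Y^{(q-1)/2}e^{-Y/2}$, and we put $\gamma=\Gamma(q)$.

We use the following known facts. For $\mathrm{SL}_2(\mathbb R)$ they are classical; see [BM09].

**(W1)** $\Psi_\nu$ is entire and $W$-invariant in $\nu$. There is a parametrization $x\mapsto t_v(x)$ of the positive part of $\mathbf T(F_v)$, with $H_v(t_v(x))-x$ constant, that has the following property. Every $\psi_v$-Whittaker function of moderate growth, of type $\tau_v$ and parameter $\nu$, restricts to a multiple of $e^{\rho(x)}\Psi_\nu(x)$.

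This combines multiplicity one with Hashizume's expansion of the completed Jacquet integral [Jac, Ha, Wa1]. At a real place, $e^{\alpha(x)}=\pi|r_\alpha|\,\alpha(t_v(x))$ for $\alpha\in\Delta$, where $r_\alpha$ is the frequency of $\psi_v$ on the root group of $\alpha$.

**(W2)** $\Psi_\nu\not\equiv0$ for every $\nu$.

Indeed, we may take $\operatorname{Re}\nu$ dominant. Then the spherical vector is cyclic [Ko], the Jacquet functional is nonzero [Wa1], and the completing gamma factors are finite and nonzero.

**(W3)** For $v\in\mathcal C$ and $\varphi,\varphi'\in C_c^\infty(\mathfrak a)$,
$$\langle\varphi,\varphi'\rangle=\frac1{|W|}\int_{\mathfrak a^*}\langle\varphi,\Psi_{i\theta}\rangle\langle\Psi_{i\theta},\varphi'\rangle\,\frac{d\theta}{|\mathbf c(i\theta)|^2}.$$

This is the Whittaker–Plancherel theorem [Wa2]. The constant is read off by translating the test functions far into the negative chamber, where $\mathcal M_\nu\sim e^\nu$.

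For $v\in\mathcal C$ put $\beta_v(\theta)=\gamma(\theta)|\mathbf c(i\theta)|^{-2}$ and $d\mathrm{Pl}_v=|W|^{-1}\beta_v\,d\theta$. In the real spherical, complex and odd cases respectively,
$$\beta_v=\prod_{\alpha>0}\tfrac{\theta_\alpha}2\tanh\tfrac{\pi\theta_\alpha}2,\qquad \beta_v=\prod_{\alpha>0}\theta_\alpha^2,\qquad \beta_v=\tfrac{\theta_\alpha}2\coth\tfrac{\pi\theta_\alpha}2 .$$
At a discrete place let $\mathrm{Pl}_v$ be the scalar $\gamma/\|\Psi\|^2=(q_v-1)/4\pi$. Put $\mathrm{Pl}=\prod_{v\mid\infty}\mathrm{Pl}_v$.

### 2.3. The theorems

Give $N(F)\backslash N(\mathbb A)$ and $N(\mathbb A_f)\backslash N(\mathbb A_f)K_f$ volume one. On $N(F_v)\backslash G(F_v)$, for $v\mid\infty$, use $e^{-2\rho(x)}dx\,dk$ with $\operatorname{vol}K_v=1$. Define the coefficient $a(f)$ and the weight $\omega(f)$ by
$$\int_{N(F)\backslash N(\mathbb A)}f(n\,t(x))\overline{\psi(n)}\,dn=a(f)\prod_{v\mid\infty}e^{\rho(x_v)}\Psi_{\nu_{f,v}}(x_v),\qquad \omega(f)=\frac{|a(f)|^2}{|Z|}\prod_{v\mid\infty}\gamma_v(\theta_{f,v}).$$

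Let $S=\mathcal C\cup P$, $\Theta=\prod_{v\in S}\Theta_v$, $\mathcal W=W^S$ and $\mathfrak m=\mathrm{Pl}\otimes\mathrm{ST}^{\otimes P}$. Write $\nu_f=\eta_f+i\theta_f$ for the parameter of $f$ at $S$.

"Invariant" means invariant under the Weyl group at every place. A bounded Borel set is *$M$-regular* if the $\varepsilon$-neighbourhood of its boundary has volume at most $M\varepsilon$ for $0<\varepsilon\le1$.

Let $\mu=(\mu_v)_{v\in\mathcal C}$ be dominant vectors in $\mathfrak a^*$. For $v\in\mathcal C$ put
$$V_v=\prod_{\alpha>0}(1+\mu_{v,\alpha})^{[F_v:\mathbb R]},\qquad R_v=\min_{\alpha>0}\mu_{v,\alpha}.$$
At discrete places put $V_v=\mathrm{Pl}_v$ and $R_v=q_v$. Let $V=\prod_{v\mid\infty} V_v$ and
$$U=\mathcal W\cdot\{\theta\in\Theta:\ \|\theta_v-\mu_v\|\le1\text{ for all }v\in\mathcal C\}.$$

**Theorem 1 (local law).** *Let $R=\max(2,\max_vR_v)$. The following hold uniformly in $\tau$ and $\mu$.*

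*(a)* $\displaystyle\sum_{\theta_f\in U}\omega(f)\ll V$.

*(b)* $\displaystyle\sum_{\theta_f\in U,\ \eta_f\ne0}\omega(f)R^{\delta\|\eta_f\|}\ll V/\log R$.

*(c) For every invariant $M$-regular set $B\subset U$,*
$$\sum_{\theta_f\in B,\ \eta_f=0}\omega(f)=\mathfrak m(B)+O_M(V/\log R).$$

Only one archimedean parameter needs to be far from the walls. The others may be bounded, or large and singular.

**Theorem 2 (expanding families).** *Suppose all archimedean places are spherical. Let $Q$ be a nonempty set of them, and put $D=\sum_{v\in Q}\dim G(F_v)/K_v$. Fix an invariant $M$-regular set $\Omega\subset(\mathfrak a^*)^Q$, and let $T\ge2$.*

*(a) For each fixed invariant $M$-regular set $B\subset\prod_{v\in S\setminus Q}\Theta_v$,*
$$\sum_{\theta_f\in T\Omega\times B}\omega(f)=\mathfrak m(T\Omega\times B)+O(T^D/\log T).$$
*The terms with $\eta_f\ne0$ contribute $O(T^D/\log T)$.*

*(b) Suppose $Q$ contains all archimedean places. For a finitely supported family $\lambda=(\lambda_p)$ of dominant cocharacters at good primes, put $s_\lambda(f)=\prod_ps_{\lambda_p}(\nu_{f,p})$ and $\|\lambda\|=\sum_pl_p\|\lambda_p\|$. There is a constant $C$ such that*
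$$\sum_{\theta_{f,\infty}\in T\Omega}\omega(f)\,s_\lambda(f)\overline{s_{\lambda'}(f)}=\mathbf 1_{\lambda=\lambda'}\mathrm{Pl}(T\Omega)+O\big(T^{D-\delta}e^{C(\|\lambda\|+\|\lambda'\|)}\big).$$

## 3. Archimedean test functions

A *packet* at $v$ is a finite family $\varphi_j\in C_c^\infty(\mathfrak a)$. Its spectral weight is the invariant function
$$\mathcal J_v(\nu)=V_v\,\gamma(\theta)^{-1}\sum_j|\langle\Psi_\nu,\varphi_j\rangle|^2 .$$
For $v\in\mathcal C$ put $d\sigma_v^0=V_v^{-1}\mathcal J_v(i\theta)\,d\mathrm{Pl}_v(\theta)$. By (W3), this measure has mass $\sum_j\|\varphi_j\|^2$.

In Lemmas 3 and 4 we fix $v\in\mathcal C$ and write $\mu=\mu_v$. We give the proofs for a real spherical place. They apply to a complex place after the substitution $(\nu,x)\mapsto(2\nu,x/2)$. They apply to an odd place with the rank one expansion in §2.2.

**Lemma 3 (standard packet).** *There are finitely many $u_j\in C_c^\infty(\mathfrak a)$, independent of $\mu$, such that the packet $\varphi_j=e^{i\mu}u_j$ has the following properties, uniformly in dominant $\mu$.*

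*(i) The measure $\sigma_v^0$ has bounded mass and bounded density.*

*(ii) $\mathcal J_v(\nu)\gg1$ for admissible $\nu$ with $\|\theta-\mu\|\le1$.*

*(iii) The function $\theta\mapsto\mathcal J_v(i\theta)$ is bounded and Lipschitz on $\|\theta-\mu\|\le1$.*

*Proof.* Write $|m|$ for the height of $m$. If $|(m,m+\nu)|\gg|m|^2$ for all $m\neq0$, then (2) gives
$$|b_m(\nu)|\le C^{|m|}/|m|!^2.\tag{4}$$
This applies to all imaginary $\nu$. Hence $\Psi_{i\theta}(x)\ll|\mathbf c(i\theta)|$ for $x$ in a compact set. This proves (i) for any choice of the $u_j$.

For (ii) and (iii) we use compactness. Let $\mu_k$ be any sequence of dominant vectors. After passing to a subsequence, we have a subset $I\subset\Delta$ and a decomposition $\mu_k=\mu_k'+\mu_k''$ such that:

* $\mu'_{k,\alpha}=0$ for $\alpha\in I$, and $\mu'_{k,\alpha}\to\infty$ for $\alpha\in\Delta\setminus I$;
* $\mu_k''$ converges to some $\mu''$;
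* each sequence $(m,w\mu_k')$ has a limit in $[-\infty,\infty]$.

Let $\Sigma_I$ be the root system generated by $I$, with Weyl group $W_I$. Define $\mathbf c^I$, $b^I_m$ and $\Psi^I$ by (2) and (3) for $\Sigma_I$. By (W1) and (W2) for $\Sigma_I$, the function $\Psi^I_\lambda$ is entire in $\lambda$ and never identically zero.

Write $\nu=i\mu_k'+\lambda$ and $C_k(\lambda)=\prod_{\alpha\in\Sigma^+\setminus\Sigma_I}\Gamma(-\nu_\alpha/2)$. We claim that for $u\in C_c^\infty(\mathfrak a)$,
$$G_k(\lambda,u):=C_k(\lambda)^{-1}\langle\Psi_\nu,e^{i\mu_k}u\rangle\longrightarrow\langle\Psi_\lambda^I,e^{i\mu''}u\rangle\tag{5}$$
locally uniformly in $\lambda\in\mathfrak a^*_{\mathbb C}$.

Consider the hyperplanes $\lambda_\alpha\in2\mathbb Z$. Consider also the hyperplanes $(m,m+w\lambda)+i\lim_k(m,w\mu'_k)=0$, for those $m\neq0$ and $w$ for which the limit is finite. This family is locally finite. First let $\lambda$ lie in a compact set that avoids it. Then (4) holds for every $w\nu$ once $k$ is large. We treat the terms of (3) separately.

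*Terms with $w\in W_I$.* Here $\mathbf c(w\nu)=C_k(\lambda)\mathbf c^I(w\lambda)$ and $w\mu'_k=\mu'_k$. If $m\in\mathbb Z_{\ge0}I$, then $b_m(w\nu)=b^I_m(w\lambda)$. Otherwise $(m,\mu'_k)\to\infty$, so $b_m(w\nu)\to0$. By (4), these terms converge to the right side of (5).

*Terms with $w\notin W_I$.* There is some $\alpha\in\Sigma^+\setminus\Sigma_I$ with $w\alpha<0$. Since $\mu'_k$ is dominant, every such $\alpha$ satisfies
$$\mu'_{k,\alpha}\le(\mu_k'-w^{-1}\mu_k')_\alpha\ll X_k:=\|w\mu_k'-\mu'_k\|.$$
Thus $X_k\to\infty$, and Stirling's formula gives $\mathbf c(w\nu)/C_k(\lambda)\ll X_k^{O(1)}$. By (4) and integration by parts, $\langle\mathcal M_{w\nu},e^{i\mu_k}u\rangle\ll_AX_k^{-A}$ for every $A$. So these terms tend to zero.

Both sides of (5) are entire. Every point is the centre of a small circle, in a generic complex line, that avoids the hyperplanes. The maximum principle on this circle and its small translates extends the convergence to all $\lambda$. This proves (5).

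Next, Stirling's formula gives, for bounded $\lambda$,
$$\frac{V_v|C_k(\lambda)|^2}{\gamma(\theta)}\asymp e^{-\eta(y_k)},\qquad y_k=\sum_{\alpha\in\Sigma^+\setminus\Sigma_I}\log(\mu'_{k,\alpha})\,\alpha^\vee.\tag{6}$$
The vector $y_k$ is $W_I$-invariant. Suppose $\nu$ is admissible and $k$ is large. The element $w$ in (1) fixes $\theta$, so it lies in $W_I$. Hence $\eta(y_k)=0$, and the left side of (6) is $\asymp1$.

Choose a sequence $u_1,u_2,\dots$ in $C_c^\infty(\mathfrak a)$ to which no nonzero continuous function is orthogonal. Suppose (ii) fails for every initial segment. Then there are dominant $\mu_k$ and admissible $\nu_k$, with $\|\theta_k-\mu_k\|\le1$, such that the packet formed from $u_1,\dots,u_k$ has $\mathcal J_v(\nu_k)<1/k$. Pass to a subsequence as above, with $\nu_k-i\mu'_k\to\lambda$. Then (5) and (6) give $\Psi^I_\lambda=0$, a contradiction. So some initial segment satisfies (ii).

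Finally, for $\eta=0$ the left side of (6) equals
$$V_v\prod_{\alpha\in\Sigma^+\setminus\Sigma_I}\big(\tfrac{\theta_\alpha}2\tanh\tfrac{\pi\theta_\alpha}2\big)^{-1}\prod_{\alpha\in\Sigma_I^+}\pi^{-1}\cosh\tfrac{\pi\theta_\alpha}2.$$
For large $k$ this is uniformly bounded and Lipschitz on $\|\theta-\mu_k\|\le1$. So is $G_k$, by (5) and Cauchy's estimates. Hence (iii) cannot fail along any sequence $\mu_k$. ∎

Fix $u\in C_c^\infty(\mathfrak a)$ with $\|u\|_2=1$ such that $\hat u(\theta)=\int e^{i\theta(x)}\overline{u(x)}\,dx$ has no zero on $\|\theta\|\le1$. Define $x_R\in\mathfrak a$ by $\alpha(x_R)=\frac18\log R$ for $\alpha\in\Delta$.

**Lemma 4 (high packet).** *Let $R$ be large and $R_v\ge R$. For the one-element packet $\varphi(x)=e^{i\mu(x)}u(x-x_R)$ we have*
$$V_v^{-1}\mathcal J_v(i\theta)\beta_v(\theta)=|\hat u(\theta-\mu)|^2+O(R^{-1/4})\qquad(\|\theta-\mu\|\le R^{1/2}).\tag{7}$$
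*For fixed $0<\varepsilon\le1/(8\dim\mathfrak a)$, the $\sigma^0_v$-mass outside the $R^\varepsilon$-neighbourhood of $W\mu$ is $O(R^{-1/8})$.*

*Proof.* By (2), $b_m(iw\theta)$ is a sum over paths $0=m_0,m_1,\dots,m_k=m$ whose steps are simple roots. A path contributes at most $C^k\prod_{j\ge1}|(m_j,m_j+iw\theta)|^{-1}$, and each factor in this product is $O(1)$.

Consecutive numbers $(m_j,w\theta)$ differ by $\gg R$, and $(m_0,w\theta)=0$. So at least $k/2$ of the factors are $O(1/R)$. Hence
$$\sum_{|m|=k}|b_m(iw\theta)|\le(C'R^{-1/2})^k.$$
On the support of $\varphi$ we have $e^{2\alpha(x)}\ll R^{1/4}$ for $\alpha\in\Delta$. Therefore $\mathcal M_{iw\theta}=e^{iw\theta}(1+O(R^{-1/4}))$ there.

Now (7) follows from (3), because $|\mathbf c(iw\theta)|=|\mathbf c(i\theta)|$ and $\hat u(w\theta-\mu)\ll R^{-1}$ for $w\ne1$.

Integrating (7) shows that the $|W|$ disjoint balls of radius $R^\varepsilon$ together carry mass $1+O(R^{-1/8})$. The total mass is $1$. ∎

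At a discrete place, the operator that moves the weight towards zero acts on radial parts as
$$\mathcal L_v=Y\partial_Y+\tfrac12Y-\tfrac12(q_v-1).$$
It annihilates $\Psi$.

**Lemma 5 (discrete packet).** *Let $R$ be large and $X=R^{1/(100[F:\mathbb Q])}$. At a discrete place there is a unit vector $\varphi\in C_c^\infty(\mathfrak a)$, supported in $|\log(Y/q_v)|\le\log X+1$, such that*
$$\mathcal J_v=1+O(X^{-1/2}),\qquad\|\mathcal L_v\varphi\|^2\ll X^{-1/2}.$$

*Proof.* Under the probability measure $|\Psi|^2dx/\|\Psi\|^2$, the variable $Y$ has the gamma distribution of shape $q_v-1\ge1$. So $\mathbb E\,Y\le q_v$ and $\mathbb E\,Y^{-1/2}\ll q_v^{-1/2}$. By Markov's inequality, the set $|\log(Y/q_v)|>\log X$ has mass $O(X^{-1/2})$.

Take $\varphi=\kappa\Psi/\|\kappa\Psi\|$. Here $0\le\kappa\le1$ is a cutoff with the required support and bounded derivative, equal to $1$ for $|\log(Y/q_v)|\le\log X$. Both claims follow, since $\mathcal L_v(\kappa\Psi)=(Y\partial_Y\kappa)\Psi$. ∎

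## 4. An exact identity

Call a continuous function $\Phi$ on $G(\mathbb A)$ a *seed* if it is $Z$-invariant, satisfies $\Phi(ng)=\psi(n)\Phi(g)$, and has compact support modulo $N(\mathbb A)$. Put
$$\mathcal P\Phi(g)=|Z|^{-1/2}\sum_{y\in N(F)\backslash G(F)}\Phi(yg).$$
The sum is locally finite.

**Lemma 6.** *If the seeds $\Phi,\Phi'$ are supported where $\alpha(H(g))>0$ for all $\alpha\in\Delta$, then $\langle\mathcal P\Phi,\mathcal P\Phi'\rangle=\langle\Phi,\Phi'\rangle$.*

*Proof.* Unfolding gives
$$\langle\mathcal P\Phi,\mathcal P\Phi'\rangle=|Z|^{-1}\int_{N(F)\backslash G(\mathbb A)}\sum_y\Phi(yg)\overline{\Phi'(g)}\,dg.$$
Let $y$ lie in the Bruhat cell of $w\neq1$. By the product formula, $H(yg)=wH(g)+H(\dot wn)$ for some $n\in N(\mathbb A)$. We have the standard inequality $\rho(H(\dot wn))\le0$. So $\rho(H(yg))<\rho(H(g))$ whenever $H(g)$ is strictly dominant.

If $H(yg)$ were also strictly dominant, the same argument for $y^{-1}$ would give the opposite inequality. Thus only $y=t\in\mathbf T(F)$ contribute.

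The integral over $N(F)\backslash N(\mathbb A)$ then vanishes unless $\psi(tnt^{-1})=\psi(n)$ for all $n$. This means $t\in Z$. ∎

For the rest of §§4–6, let $R$ be large. Choose a standard or high packet at each $v\in\mathcal C$, and the discrete packet at the other archimedean places. **Assume that some packet is high or that some $q_v\ge R$.**

For each choice of one member $\varphi_v$ from every packet, form the seed $\Phi=\phi_f\prod_{v\mid\infty}\phi_v$, where
$$\phi_v(n\,t_v(x)k)=\psi_v(n)e^{\rho(x)}\varphi_v(x)\tau_v(k).$$
The function $\phi_f$ is supported on $N(\mathbb A_f)K_f$ and is given there by $\phi_f(nk)=\psi(n)\chi(k)$. There are $O(1)$ such seeds. On their supports,
$$\alpha(H(g))\ge(\tfrac18-\tfrac1{100})\log R-O(1)\ge\tfrac1{10}\log R\qquad(\alpha\in\Delta).\tag{8}$$

Let $\sigma$ be the sum of the joint spectral measures of the vectors $\mathcal P\Phi\in\mathcal H$. We regard it as an invariant measure on admissible parameters at $\mathcal C$ and at any finite set of good primes. These measures are compatible as the set grows, so we omit the set from the notation. Put
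$$\sigma^0=\bigotimes_{v\in\mathcal C}\sigma_v^0\otimes\bigotimes_p\mathrm{ST}.$$

A function has *bandwidth* at most $L$ if it is the integral of $e^{\nu(x)}$ against a finite complex measure on the set $\{x\in\prod_v\Lambda_v:\sum_vl_v\|x_v\|\le L\}$.

**Proposition 7.** *There is $\delta_1>0$ such that, with $L=\delta_1\log R$,*
$$\int h\,d\sigma=\int h\,d\sigma^0\qquad\text{for }h\text{ of bandwidth at most }L,\tag{9}$$
$$\int|h|^2d\sigma=\int|h|^2d\sigma^0\qquad\text{for invariant }h\text{ of bandwidth at most }L/2.\tag{10}$$

*Proof.* By invariance and Fubini's theorem, it suffices to prove (9) for $h=\prod_v h_v$ with $h_v=\sum_we^{w\nu_v(x_v)}$.

At $v\in\mathcal C$, multiply $h_v$ by $k(\varepsilon\nu_v)$, where $k$ is an invariant Paley–Wiener function with $k(0)=1$. Since $\eta_v$ is bounded, dominated convergence will remove this factor as $\varepsilon\to0$.

Now each $h_v$ is the transform of a Hecke kernel supported on Cartan double cosets of norm at most $\|x_v\|+O(\varepsilon)$. At spherical places this is the spherical Paley–Wiener theorem [He]. At odd places it is the corresponding property of the weight one Selberg transform. At primes it is the triangularity of the Satake isomorphism.

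By convexity of the Iwasawa projection, the resulting convolution operator $\mathcal T_h$ moves $H$ by $O(L+\varepsilon)$. For small $\delta_1$, (8) and Lemma 6 therefore give
$$\langle\mathcal T_h\mathcal P\Phi,\mathcal P\Phi\rangle=\langle\mathcal T_h\Phi,\Phi\rangle=\prod_v\langle\mathcal T_{h_v}\phi_v,\phi_v\rangle.$$
For $v\in\mathcal C$, the local factor summed over the packet is $\int h_v\,d\sigma_v^0$, by (W3).

At a good prime, let $W_\nu$ be the unramified Whittaker function with $W_\nu(1)=1$, for tempered $\nu$. Then $\langle\mathcal T_{h_p}\phi_p,W_\nu\rangle=h_p(\nu)$. By the Casselman–Shalika formula [CS], the left side is a finite linear combination of the $\overline{s_\lambda(\nu)}$. The coefficient of $s_0=1$ is $\langle\mathcal T_{h_p}\phi_p,\phi_p\rangle$. So this local factor is $\int h_p\,d\mathrm{ST}$. This proves (9).

For invariant $h$ and admissible $\nu$, (1) gives $|h(\nu)|^2=h(\nu)\overline{h(-\bar\nu)}$. The right side has bandwidth at most $L$, so (10) follows from (9). ∎

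## 5. Removing the non-cuspidal spectrum

Define $\sigma^c$ in the same way as $\sigma$, using the projections of the $\mathcal P\Phi$ to $\mathcal H_0$. Unfolding gives
$$\langle f,\mathcal P\Phi\rangle=|Z|^{-1/2}a(f)\prod_{v\mid\infty}\langle\Psi_{\nu_{f,v}},\varphi_v\rangle.$$
Put $\mathcal J=\prod_{v\mid\infty}\mathcal J_v$. For bounded invariant $g$ we obtain
$$\int g\,d\sigma^c=V^{-1}\sum_f\omega(f)\mathcal J(\nu_f)g(\nu_f).\tag{11}$$

**Proposition 8.** *The measure $\sigma-\sigma^c$ is positive and has mass $O(R^{-\delta})$.*

*Proof.* Positivity holds because the projection to $\mathcal H_0$ commutes with the Hecke algebras.

*Case 1: there is a discrete place.* Then $G=\mathrm{SL}_2$. At each discrete place $v$, the operator $\mathcal L_v^*\mathcal L_v$ on $\mathcal H$ is the Casimir operator minus $\frac{q_v}2(1-\frac{q_v}2)$. Its spectrum lies in $\{0\}\cup[3/16,\infty)$, by the classification of the unitary dual and [GJ].

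Its kernel is cuspidal, since the continuous spectrum has Casimir eigenvalues at least $1/4$ and the residual spectrum has weight zero. So $\mathcal H_0$ is the joint kernel of these commuting operators.

By Lemmas 6 and 5, the mass of $\sigma-\sigma^c$ is at most
$$\tfrac{16}3\sum_{\Phi,v}\|\mathcal L_v\mathcal P\Phi\|^2=\tfrac{16}3\sum_{\Phi,v}\|\mathcal L_v\Phi\|^2\ll R^{-\delta}.$$

*Case 2: there is no discrete place.* We construct an invariant function of small bandwidth that equals $1$ on the non-cuspidal spectrum and is small in $L^2(\sigma^0)$.

**Step 1: auxiliary primes.** Choose an ideal $\mathfrak n$ such that $\ker\chi$ contains the principal congruence subgroup $K(\mathfrak n)$. Let $\mathcal Q$ be the set of good primes of norm at most $X$ that are trivial in the narrow ray class group modulo $\mathfrak n$. Then $|\mathcal Q|\gg X/\log X$ for large $X$.

Each $p\in\mathcal Q$ has a totally positive generator $\pi_p\equiv1\pmod{\mathfrak n}$. By the unit theorem we can arrange $\log|\pi_p|_v=O(\log X)$ for all $v\mid\infty$.

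Choose a positive multiple in $X_*(\mathbf T)$ of each fundamental coweight. For each of these cocharacters $\lambda$, put
$$z_{p,\lambda}(\nu)=\prod_{v\mid\infty}|\pi_p|_v^{\nu_v(\lambda)},\qquad\mathcal E_\lambda(z,\nu_p)=\prod_{w\in W}\big(1-ze^{\nu_p(w\lambda)}\big).$$

**Step 2: the Eisenstein relation.** By Langlands' spectral decomposition [MW], $\sigma-\sigma^c$ is carried by parameters of representations $\mathrm{Ind}\,\Pi$ that contain a vector of type $\tau\chi$. Here $\Pi$ is a cuspidal representation, not necessarily unitary, of a proper standard Levi subgroup.

One of our cocharacters $\lambda$ is central in this Levi subgroup. Composing it with the central character of $\Pi$ gives a Hecke character $\zeta$. Since $K(\mathfrak n)$ is normal in $\prod_pG(\mathcal O_p)$, the Iwasawa decomposition shows that $\zeta$ is trivial on finite units congruent to $1$ modulo $\mathfrak n$.

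For suitable representatives of the parameters we have $\zeta_p(\pi_p)=e^{\nu_p(\lambda)}$, and $\zeta_v(\pi_p)=|\pi_p|_v^{\nu_v(\lambda)}$ for $v\mid\infty$. The relation $\zeta(\pi_p)=1$ now gives
$$\mathcal E_\lambda(z_{p,\lambda}(\nu),\nu_p)=0\qquad\text{for all }p\in\mathcal Q.\tag{12}$$
The cocharacter $\lambda$ and the archimedean representatives in (12) do not depend on $p$.

**Step 3: a detector with mean zero.** Write $\mathcal E_\lambda(z,\nu_p)=\sum_je_j(z)s_{\lambda_j}(\nu_p)$, with distinct $\lambda_j$ and polynomials $e_j$. For each $z\in\mathbb C$, the function $\mathcal E_\lambda(z,\cdot)$ is not identically zero. So the $e_j$ have no common root, and there are polynomials $d_j$ with $\sum_j d_je_j=1$. Put
$$A_\lambda(z,\nu_p)=1-\mathcal E_\lambda(z,\nu_p)\sum_jd_j(z)s_{\lambda_j}(-\nu_p).$$
Then $A_\lambda=1$ wherever $\mathcal E_\lambda=0$. By orthonormality of characters, $\int A_\lambda(z,\cdot)\,d\mathrm{ST}=0$ for every $z$.

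**Step 4: amplification.** Put
$$\Xi_\lambda(\nu)=\frac1{|\mathcal Q|}\sum_{p\in\mathcal Q}A_\lambda(z_{p,\lambda}(\nu),\nu_p),\qquad\Xi(\nu)=1-\prod_\lambda\prod_{w\in W^{\mathcal C}}\big(1-\Xi_\lambda(w\nu)\big).$$
The function $\Xi$ is invariant and has bandwidth $O(\log X)$. By (12), it equals $1$ almost everywhere for $\sigma-\sigma^c$.

On tempered parameters the $\Xi_\lambda$ are bounded, so $|\Xi|\ll\sum_{\lambda,w}|\Xi_\lambda(w\nu)|$. For fixed tempered $\nu_\infty$, the summands of $\Xi_\lambda$ are bounded, independent and of mean zero under the product Sato–Tate measure. Hence $\int|\Xi|^2d\sigma^0\ll|\mathcal Q|^{-1}$.

Take $X$ to be a power of $R$ small enough for (10) to apply. Then the mass of $\sigma-\sigma^c$ is at most
$$\int|\Xi|^2d\sigma=\int|\Xi|^2d\sigma^0\ll R^{-\delta}.\qquad∎$$

## 6. Sharp cutoffs without temperedness

We now use only the places in $S$. After enlarging $P$ we may assume $d=\dim\Theta\ge1$. Put $\Lambda=\prod_{v\in S}\Lambda_v$, with its Euclidean norm. By Lemmas 3 and 4,
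$$\sigma^0\le C\,d\theta+\sigma',\qquad\text{where }\sigma'\text{ has mass }O(R^{-1/8}).\tag{13}$$

Fix a smooth radial function $k\ge0$ on $\Lambda\otimes\mathbb R$ that is positive exactly on the open unit ball and has $k(0)=1$. For $\ell\ge1$ put
$$K_\ell(\nu)=\int_\Lambda k(x/\ell)e^{\nu(x)}dx.$$
Fourier inversion, the Paley–Wiener estimate and Poisson summation in the discrete variables give
$$\int_\Theta K_\ell(\nu-i\theta')\,d\theta'=1,\qquad K_\ell(\eta+i\theta)\ll_A\ell^de^{\ell\|\eta\|}(1+\ell\|\theta\|)^{-A}.\tag{14}$$
Here $\|\theta\|$ is the distance to $0$ in $\Theta$. For large $\ell$ and $\|\theta\|\le1/\ell$ we also have
$$\operatorname{Re}K_\ell(\eta+i\theta)\ge\cos(1)\int_\Lambda k(x/\ell)e^{\eta(x)}dx\gg\ell^de^{\ell\|\eta\|/2}.\tag{15}$$

Write $\operatorname{osc}_\varepsilon g(\theta)$ for the oscillation of $g$ on the open ball of radius $\varepsilon$ about $\theta$.

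**Proposition 9.** *Let $\ell=\delta_2\log R$, with $\delta_2>0$ sufficiently small.*

*(i) Uniformly in $\theta_0\in\Theta$,*
$$\int_{\|\theta-\theta_0\|\le1/\ell}e^{\ell\|\eta\|}d\sigma\ll\ell^{-d}.$$

*(ii) Let $g$ be a bounded Borel function of compact support on $\Theta$. Suppose $\int\operatorname{osc}_\varepsilon g\,d\theta\ll\varepsilon+\varepsilon^d$ for all $\varepsilon>0$. Then*
$$\int g(\theta)\,d\sigma=\int g\,d\sigma^0+O(1/\ell).$$

*Proof.* (i) Put $y(\nu)=\ell^{-d}K_\ell(\nu-i\theta_0)$, and consider the power sums
$$h_j(\nu)=\sum_{w\in\mathcal W}y(w\nu)^j,\qquad1\le j\le|\mathcal W|.$$
They are invariant. For small $\delta_2$ they have bandwidth at most $L/2$.

Newton's identities imply $\max_i|z_i|\ll_n\max_{j\le n}|\sum_iz_i^j|^{1/j}$ for any complex $z_1,\dots,z_n$. Together with (15), this gives
$$\sum_j|h_j(\nu)|^2\gg e^{\ell\|\eta\|}\qquad\text{when }\|\theta-\theta_0\|\le1/\ell.$$
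On the other hand, (10), (13) and (14) give $\int|h_j|^2d\sigma=\int|h_j|^2d\sigma^0\ll\ell^{-d}$.

(ii) The function $g_\ell(\nu)=\int g(\theta')K_\ell(\nu-i\theta')\,d\theta'$ has bandwidth at most $L$. So it has the same integral for $\sigma$ and $\sigma^0$. By (14),
$$|g_\ell(\nu)-g(\theta)|\ll e^{\ell\|\eta\|}\sum_{j\ge1}j^{-d-2}\operatorname{osc}_{j/\ell}g(\theta).$$
If $\|\theta-\theta_0\|\le1/\ell$, then $\operatorname{osc}_{j/\ell}g(\theta)\le\operatorname{osc}_{(j+1)/\ell}g(\theta_0)$. Average this over $\theta_0$ and apply (i). We get
$$\int e^{\ell\|\eta\|}\operatorname{osc}_{j/\ell}g(\theta)\,d\sigma\ll\int_\Theta\operatorname{osc}_{(j+1)/\ell}g\,d\theta_0\ll j^d/\ell.$$
So $\int|g_\ell-g|\,d\sigma\ll1/\ell$. The same argument applies to $\sigma^0$, which satisfies (i) by (13). ∎

## 7. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** First let $R$ be large. If $R=R_v$ for some $v\in\mathcal C$, use the high packet at one such place. Use standard or discrete packets at all other places. The assumption of §4 then holds.

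At the high place, admissible parameters with $\|\theta_v-\mu_v\|\le1$ are tempered, by (1). So Lemmas 3–5 give $\mathcal J(\nu)\gg1$ for all admissible $\nu$ with $\theta\in U$. By (9), $\sigma$ has mass $O(1)$. Now (11) proves (a).

If $\eta\ne0$, then (1) shows that $\theta$ is fixed by some $w\ne1$ in $\mathcal W$. The points of $U$ with this property are covered by $O(\ell^{d-1})$ balls of radius $1/\ell$. Proposition 9(i) gives
$$\int_{\theta\in U,\ \eta\ne0}e^{\ell\|\eta\|}d\sigma\ll1/\ell.\tag{16}$$
With (11), this proves (b).

By Lemmas 3–5, on $U$ we have $\mathcal J(i\theta)=\mathcal J^0(\theta)(1+O(R^{-\delta}))$, where $\mathcal J^0\asymp1$ is invariant and uniformly Lipschitz. Explicitly, the factors of $\mathcal J^0$ are:

* $\mathcal J_v(i\theta_v)$ at places with the standard packet;
* $V_v\beta_v(\theta_v)^{-1}|\hat u(\theta_v-\mu_v)|^2$ at the high place, for dominant $\theta_v$;
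* $1$ at discrete places.

Since $B$ is $M$-regular, Proposition 9(ii) applies to $g=\mathbf 1_B/\mathcal J^0$. By (11), (16), Proposition 8 and part (a),
$$V\int g\,d\sigma=\sum_{\theta_f\in B,\ \eta_f=0}\omega(f)+O(V/\ell).$$
By the definition of $\sigma^0$,
$$V\int g\,d\sigma^0=\mathfrak m(B)+O(VR^{-\delta}).$$
This proves (c).

Now let $R$ be bounded. Then (b) and (c) follow from (a), since $\eta_f$ is bounded and $\mathfrak m(U)\ll V$. Only finitely many $q_v$ occur. Use standard packets on $\mathcal C$, and fixed test functions with $\mathcal J_v>0$ at the discrete places. The seeds are uniformly bounded and supported in a fixed compact set modulo $N(\mathbb A)$. Hence $\|\mathcal P\Phi\|\ll1$. Now (a) follows from (11), Lemma 3(ii) and Bessel's inequality. ∎

**Proof of Theorem 2.** We may assume that $T$ is large. Partition the dominant chamber at each archimedean place into congruent half-open parallelepipeds of diameter at most $1$. Call the products of their Weyl orbits *cells*.

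The cells meeting $T\Omega$ satisfy $\sum V\ll T^D$. Those within distance $O(\sqrt T)$ of the boundary of $T\Omega$, or of a wall at a place of $Q$, satisfy $\sum V\ll T^{D-1/2}$. Call their union the *boundary region*. By Theorem 1(a), its total $\omega$-weight is $O(T^{D-1/2})$. The same bound holds for its Plancherel measure.

(a) On the remaining cells we have $R\ge\sqrt T$, and $T\Omega\times B$ cuts out uniformly regular sets. Sum Theorem 1(b) and (c) over these cells.

(b) Put $h(\nu)=s_\lambda(\nu)s_{\lambda'}(-\nu)$. By (1), on admissible parameters $h=s_\lambda\overline{s_{\lambda'}}$ and
$$|h|\le\mathcal N:=e^{C(\|\lambda\|+\|\lambda'\|)}.$$
Let $R=\sqrt T$. We may assume $\|\lambda\|+\|\lambda'\|\le\delta_1\log R$. Otherwise the claim follows from Theorem 1(a) after increasing $C$.

Let $\mathcal R$ be the set of dominant $\mu\in T\Omega$ with all $R_v\ge R$. For $\mu\in\mathcal R$, use high packets at every place. Then $\int h\,d\sigma=\mathbf 1_{\lambda=\lambda'}$, by (9).

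In the rest of the proof, $\theta$ denotes only the archimedean coordinates, and $\theta_f$ is taken dominant. Put $\varrho=R^{\varepsilon}$ with $\varepsilon=1/(8|Q|\dim\mathfrak a)$.

We first bound the tail of $\sigma$. Let $g$ be the indicator function of the $\varrho/2$-neighbourhood of $W^Q\mu$. Let $g_1$ be its convolution with $K_1$ in the archimedean variables. By (14), $|g_1(\nu)|\le1/2$ for admissible $\nu$ with $\operatorname{dist}(\theta,W^Q\mu)>\varrho$. Also $1-g_1(i\theta)\ll R^{-1}$ when this distance is at most $\varrho/4$. So (10) and Lemma 4 give
$$\sigma\{\operatorname{dist}(\theta,W^Q\mu)>\varrho\}\le4\int|1-g_1|^2d\sigma^0\ll R^{-1/8}.$$

Forms with $\|\theta_f-\mu\|\le\varrho$ are tempered at infinity, by (1). Put $\beta=\prod_v\beta_v$ and $\mathcal G(\theta)=\prod_v|\hat u(\theta_v)|^2$, so that $\int\mathcal G\,d\theta=1$. Then (7), (11) and Proposition 8 give
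$$\mathbf 1_{\lambda=\lambda'}=\sum_{\|\theta_f-\mu\|\le\varrho}\frac{\omega(f)h(\nu_f)}{\beta(\theta_f)}\Big(\mathcal G(\theta_f-\mu)+O(R^{-1/4})\Big)+O(\mathcal NR^{-\delta}).$$

Multiply by $\beta(\mu)$ and integrate over $\mu\in\mathcal R$. The left side becomes $\mathbf 1_{\lambda=\lambda'}\mathrm{Pl}(T\Omega)+O(T^{D-1/2})$.

On the right, $\beta(\mu)/\beta(\theta_f)=1+O(\varrho/R)$. So the coefficient of $\omega(f)h(\nu_f)$ is:

* $1+O(R^{-1/8})$, if the ball of radius $\varrho$ about $\theta_f$ lies in $\mathcal R$;
* $0$, if that ball misses $\mathcal R$;
* $O(1)$ otherwise.

It differs from $\mathbf 1_{T\Omega}(\theta_f)(1+O(R^{-1/8}))$ only in the boundary region. The total error is therefore $O(\mathcal NT^{D-\delta})$. ∎

## 8. Proofs of Theorems A and B

**Proof of Theorem A.** Take $G=\mathrm{SL}_2$. Let $K_f$ be the closure of $\Gamma_0(I)$, with the character induced by the nebentypus, and let $\psi$ be the character attached to $r$. The primes in $P$ are good. By strong approximation, the adelic and classical spaces of forms agree.

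A representation $\varpi$ with $c^r(\varpi)\neq0$ is generic. So it supplies exactly one basis vector $f$, for exactly one type $\tau$. This vector has weight $q_j\operatorname{sgn}r_j$ at the place $j$. Here $q_j\ge2$ is the absolute value of the extreme weight if $\varpi_j$ is in the discrete series, and $q_j=\xi_j$ otherwise.

Write $\lambda_{\varpi,j}=\frac14-s_j^2$. The normalization in [BM09, (2.26)–(2.28)] amounts to
$$|c^r(\varpi)|^2=C_1\frac{|a(f)|^2}{|Z|}\prod_j\Gamma\big(\tfrac{1+q_j}2+s_j\big)\Gamma\big(\tfrac{1+q_j}2-s_j\big),$$
with $C_1$ independent of $\varpi$. Thus $|c^r(\varpi)|^2=C_1\omega(f)$ if $\varpi$ is tempered at infinity. In general $|c^r(\varpi)|^2\asymp\omega(f)$, by [GJ].

By §2.2, our measures $\mathrm{Pl}_v$, summed over the types of parity $\xi_v$, give $(4\pi)^{-1}\mathrm{Pl}^{\rm BM}_{\xi_v}$.

At a tempered prime, $\lambda_{\varpi,\mathfrak p}=2\sqrt{\mathrm N\mathfrak p}\,|\cos(\theta_{\mathfrak p}(\alpha^\vee)/2)|$. This map sends $\mathrm{ST}$ to $\mathrm{ST}_{\mathfrak p}$. The preimages of intervals are uniformly regular.

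For the boxes in (ii), we have $\log R\asymp\log 2V$, and the two meanings of $V$ are comparable. So Theorem 1(b) and (c) give (ii), with the constant $C_1(4\pi)^{-[F:\mathbb Q]}$ in the main term.

For (i), sum over boxes with integers $k_j\ll\sqrt t$ for $j\in Q$ and $k_j\ll1$ otherwise. Use Theorem 1(b) for the exceptional eigenvalues. The total error is
$$\ll\sum V/\log 2V\ll t^{|Q|}/\log t.$$
Finally, comparison with the case $P=\emptyset$ of [BM, Theorem 1.1] identifies $C_1(4\pi)^{-[F:\mathbb Q]}$ with the constant in $N_0$. ∎

**Proof of Theorem B.** Take $F=\mathbb Q$, $G=\mathrm{PGL}_n$, full level and the standard character $\psi$. For even $n$, sum over the two spherical types, which correspond to even and odd forms.

The function $e^{\rho}\Psi_\nu$ is a fixed multiple of the completed Jacquet–Whittaker function. So the Rankin–Selberg formula for the first coefficient (see [GSW, §1.1]) reads
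$$|a(f)|^{-2}=c_n'\,L(1,f,\mathrm{Ad})\prod_{\alpha>0}\Gamma(\tfrac{1+\nu_\alpha}2)\Gamma(\tfrac{1-\nu_\alpha}2).$$
Hence $c_n'\omega(f)=1/L(1,f,\mathrm{Ad})$ when $f$ is tempered at infinity.

In general the two sides are comparable, by Stirling's formula and the bound $|\eta_\alpha|\le1-2/(n^2+1)$ of [LRS]. Forms that are not tempered at infinity have $\theta_{f,\infty}$ on a wall. So those with $\lambda_f\le T^2$ have total weight $O(T^{D-1/2})$.

For the other forms, $\lambda_f=\|\rho\|^2+\|\theta_{f,\infty}\|^2$. By [CS], $A_f(\mathbf m)=s_\lambda(f)$, where $\mathbf m\mapsto\lambda$ is injective and $\|\lambda\|\ll\log\prod_i m_i$.

Now apply Theorem 2(b), with $\Omega$ the unit ball and $T$ replaced by $(T^2-\|\rho\|^2)^{1/2}$. The explicit formula for $\beta_v$ gives $\mathrm{Pl}(T\Omega)=cT^D+O(T^{D-1})$ with $c>0$. This completes the proof. ∎

## References

[Bl] V. Blomer, *Applications of the Kuznetsov formula on GL(3)*, Invent. Math. 194 (2013).

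[BBR] V. Blomer, J. Buttcane, N. Raulf, *A Sato–Tate law for GL(3)*, Comment. Math. Helv. 89 (2014).

[BM] R. W. Bruggeman, R. J. Miatello, *Eigenvalues of Hecke operators on Hilbert modular groups*, Asian J. Math. 17 (2013).

[BM09] R. W. Bruggeman, R. J. Miatello, *Sum formula for SL₂ over a totally real number field*, Mem. Amer. Math. Soc. 197 (2009).

[CS] W. Casselman, J. Shalika, *The unramified principal series of p-adic groups II*, Compositio Math. 41 (1980).

[Co] F. Comtat, *A weighted vertical Sato–Tate law for Maaß forms on GSp₄*, arXiv:2409.06027.

[FM] T. Finis, J. Matz, *On the asymptotics of Hecke operators for reductive groups*, Math. Ann. 380 (2021).

[GJ] S. Gelbart, H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. École Norm. Sup. 11 (1978).

[GK] D. Goldfeld, A. Kontorovich, *On the GL(3) Kuznetsov formula with applications to symmetry types of families of L-functions*, in *Automorphic representations and L-functions*, Tata Institute, 2013.

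[GSW4] D. Goldfeld, E. Stade, M. Woodbury, *An orthogonality relation for GL(4,ℝ)*, Forum Math. Sigma 9 (2021).

[GSW] D. Goldfeld, E. Stade, M. Woodbury, *An asymptotic orthogonality relation for GL(n,ℝ)*, Algebra Number Theory 19 (2025), 2185–2260.

[Ha] M. Hashizume, *Whittaker functions on semisimple Lie groups*, Hiroshima Math. J. 12 (1982).

[He] S. Helgason, *Groups and geometric analysis*, Academic Press, 1984, Chapter IV.

[Jac] H. Jacquet, *Fonctions de Whittaker associées aux groupes de Chevalley*, Bull. Soc. Math. France 95 (1967).

[Ja] S. Jana, *Applications of analytic newvectors for GL(n)*, arXiv:2001.09640.

[Ko] B. Kostant, *On the existence and irreducibility of certain series of representations*, Bull. Amer. Math. Soc. 75 (1969).

[LLW] Y.-K. Lau, C. Li, Y. Wang, *Quantitative analysis of the Satake parameters of GL₂ representations with prescribed local representations*, Acta Arith. 164 (2014), 355–379.

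[LW] Y.-K. Lau, Y. Wang, *Quantitative version of the joint distribution of eigenvalues of the Hecke operators*, J. Number Theory 131 (2011), 2252–2281.

[LV] E. Lindenstrauss, A. Venkatesh, *Existence and Weyl's law for spherical cusp forms*, Geom. Funct. Anal. 17 (2007).

[LRS] W. Luo, Z. Rudnick, P. Sarnak, *On Selberg's eigenvalue conjecture*, Geom. Funct. Anal. 5 (1995).

[MT] J. Matz, N. Templier, *Sato–Tate equidistribution for families of Hecke–Maass forms on SL(n,ℝ)/SO(n)*, arXiv:1505.07285.

[MV] R. J. Miatello, A. Villanueva, *Joint distribution of eigenvalues of Hecke and Casimir operators for Hilbert Maass forms*, arXiv:2002.05144.

[MW] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge University Press, 1995.

[MS] M. R. Murty, K. Sinha, *Effective equidistribution of eigenvalues of Hecke operators*, J. Number Theory 129 (2009).

[Th] J. Thorner, *Power sums and Siegel-type zero-free regions for L-functions*, arXiv:2608.12257.

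[Wa1] N. R. Wallach, *Real reductive groups II*, Academic Press, 1992, Chapter 15.

[Wa2] N. R. Wallach, *The spherical Whittaker inversion theorem and the quantum non-periodic Toda lattice*, arXiv:2303.11256.

[Wo] T. A. Wong, *A vertical Sato–Tate law for GL(4)*, arXiv:2509.13256.

[Zh] F. Zhou, *Weighted Sato–Tate vertical distribution of the Satake parameter of Maass forms on PGL(N)*, arXiv:1303.0889.
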